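\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{{\rm dist}}
\newcommand{\const}{{\rm const}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Ic}{\mathscr{I}}
\newcommand{\Rc}{\mathscr{R}}
\newcommand{\Zc}{\mathscr{Z}}

\title{Non-existence of Green currents for meromorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

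\begin{abstract}
Let $f$ be a dominant meromorphic self-map of $\P^k$, algebraically stable in all bidegrees, whose dynamical degrees satisfy $d_{p-1}<d_p$. For $p=1$ and $p=k$, the normalized preimages under $f^n$ of almost every linear subspace of codimension $p$ converge to a Green current. We show that this fails for all other values of $p$: there are cubic maps for which neither these currents nor their Ces\`aro means converge, for any $2\le p\le k-1$. The existence of the Green current is not even invariant under the field automorphisms of $\C$. We also give polynomial and birational examples.
\end{abstract}

\section{Introduction}

Let $f$ be a dominant meromorphic self-map of $\P^k$ and $\omega$ the Fubini--Study form of mass $1$. We write $\deg_p(f)$ for the mass of $f^*(\omega^p)$, and $d_p:=\lim\deg_p(f^n)^{1/n}$ for the dynamical degree of order $p$. The map is {\it algebraically $p$-stable} if $\deg_p(f^n)=d_p^n$ for all $n$, and {\it totally algebraically stable} if this holds for all $p$.

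Suppose that $f$ is algebraically $p$-stable and that $d_{p-1}<d_p$. The currents $d_p^{-n}(f^n)^*(\omega^p)$ are positive, closed and of mass $1$. By a theorem of Russakovskii and Shiffman \cite{RS}, the normalized preimages of almost every linear subspace of codimension $p$ have the same limit values. If there is only one limit value, it is called {\it the Green $(p,p)$-current} of $f$. This current exists when $p=1$ \cite{Sibony} and when $p=k$ \cite{RS, Guedj1}, and it has been expected to exist for every $p$. We show that these two cases are the only ones in which it always exists.

Put $u:=(3+4i)/5$. This number has modulus $1$ and is not a root of unity. For $k\ge3$ and $s,t\in\C\setminus\{0,1\}$, let $f=f_{s,t}$ be the map of $\P^k$ given on $\C^k$ by
\begin{equation}\label{eq_f}
f(x,y,w_1,\ldots,w_{k-2}):=\big(ux+r(x)y,\ r(x)y,\ c(x)w_1^2,\ldots,c(x)w_{k-2}^2\big),
\end{equation}
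where
$$c(x):=\frac{x-s}{(x-1)^2}\qquad\mbox{and}\qquad r(x):=2(x-t)\,c(x).$$
Denote by $\T$ the torus $\{|s|=|t|=1\}$.

\begin{theorem}\label{th_main}
There is a dense $G_\delta$ subset $\Rc$ of $\T$ such that, for $(s,t)\in\Rc$ and $k\ge3$, the map $f=f_{s,t}$ has the following properties.
\begin{enumerate}
\item[{\rm (a)}] It is totally algebraically stable, with $d_p=3\cdot2^{p-1}$ for $1\le p\le k-1$ and $d_k=2^{k-2}$.
\item[{\rm (b)}] For every $2\le p\le k-1$, the sequence $d_p^{-n}(f^n)^*(\omega^p)$ does not converge, and neither do its Ces\`aro means.
\item[{\rm (c)}] The same is true of $d_p^{-n}(f^n)^*[V]$, for every linear subspace $V$ of codimension $p$ outside a pluripolar subset of the Grassmannian.
\end{enumerate}
\end{theorem}

Since $d_{k-1}$ exceeds the other dynamical degrees, these maps are cohomologically hyperbolic. For $k=3$, one limit value of $6^{-n}(f^n)^*(\omega^2)$ is supported in a plane, and another has Lelong number $1$ at a point outside this plane, see Remark \ref{rk_limits}.

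Other members of the family do have a Green current. For them, the convergence of the preimages of subvarieties is weaker than what is conjectured for holomorphic maps. Below, $\dist(S,S')$ is the supremum of $|\langle S-S',\Phi\rangle|$ over the test forms $\Phi$ of $\mathscr{C}^2$-norm at most $1$.

\begin{theorem}\label{th_lines}
Let $k=3$ and assume that $|s|$ and $|t|$ are different from $0$ and $1$. Then $f=f_{s,t}$ is totally algebraically stable and $6^{-n}(f^n)^*(\omega^2)$ converge to a current $T_2$. However:
\begin{enumerate}
\item[{\rm (a)}] The lines $V$ for which $6^{-n}(f^n)^*[V]$ do not converge to $T_2$ form a Zariski dense subset of the Grassmannian.
\item[{\rm (b)}] Let $\epsilon_n\to0$ and let $\Zc$ be a countable union of proper algebraic subsets of the Grassmannian. There is a line $V\not\in\Zc$ such that $\dist(6^{-n}(f^n)^*[V],T_2)>\epsilon_n$ for infinitely many $n$.
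\end{enumerate}
\end{theorem}

Comparing the two theorems shows that no algebraic condition on a map can characterize the existence of its Green currents.

\begin{corollary}\label{cor_galois}
There are two totally algebraically stable maps of $\P^3$ with $d_1<d_2$, conjugate under a field automorphism of $\C$, of which exactly one has a Green $(2,2)$-current.
\end{corollary}

The divergence also occurs for polynomial maps and for birational maps.

\begin{theorem}\label{th_other}
{\rm (a)} For every $k\ge4$, there is a homogeneous cubic polynomial map of $\C^k$, totally algebraically stable on $\P^k$ and with $d_0<\cdots<d_{k-1}$, which has no Green $(p,p)$-current for any $3\le p\le k-1$.

{\rm (b)} There are a birational self-map $\varphi$ of $X:=\P^2\times\P^1\times\P^1$ and a K\"ahler form $\omega_X$ with the following properties. The degree $d_2(\varphi)$ exceeds the other dynamical degrees, the mass of $(\varphi^n)^*(\omega_X^2)$ is comparable to $d_2(\varphi)^n$, and no sequence of positive multiples of the currents $(\varphi^n)^*(\omega_X^2)$, $n\geq 1$, converges to a non-zero current.
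\end{theorem}

Let us outline the proof of Theorem \ref{th_main}. The first two coordinates of $f$ define a birational map $g$ of the plane. It rotates the line $\{y=0\}$, has an indeterminacy point $(1,0)$ on this line, and contracts $\{x=s\}$ and $\{x=t\}$ to two other points of it. If the orbit of one of these points hits $(1,0)$, the dynamical degree of $g$ drops. For nearby parameters and a suitable $n$, almost all the orbits which carry $(g^n)^*(\omega)$ must then pass extremely close to $(1,0)$. The remaining coordinates keep a record of this event: on the preimage of a line, $\log|w_i|$ is essentially $-\sum_{j<n}2^{-j-1}\log|c\circ g^j|$. The main point is to control the sign of this sum, whose terms may be very large with both signs, see Proposition \ref{prop_resonance}. A resonance of $t$ sends the mass to $w=0$, while a resonance of $s$ sends it to $w=\infty$. For a Baire generic parameter, each of the two effects prevails infinitely often. In particular, the parameters in Theorem \ref{th_main} are not explicit.

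Birational maps with a Liouville rotation on an invariant line were considered by Favre \cite{Favre} and by Diller and Guedj \cite{DG}. The work closest to ours is that of Buff \cite{Buff}, who applied a Baire argument to such a family and found Green $(1,1)$-currents carried by pluripolar sets. We borrow from these papers the rotation and the approximation by unstable parameters. In their setting the Green current always exists. What is added here is the competition between two resonances, and its effect on currents of higher bidegree.

For holomorphic maps, the Green $(p,p)$-current is the $p$-th power of the Green $(1,1)$-current. After the works of Forn\ae ss and Sibony \cite{FS} and of Favre and Jonsson \cite{FJ}, Dinh and Sibony \cite{DS1} proved that the preimages of a Zariski generic hypersurface equidistribute. They conjectured the same in every codimension and suggested an extension to meromorphic maps. Exponential speeds are obtained in \cite{DS2, Taflin, Ahn}, and \cite{DS3} surveys these questions. Our results do not bear on the holomorphic case.

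For meromorphic maps, the convergence of $d_p^{-n}(f^n)^*(\omega^p)$ in the dominant bidegree is the first step of the program described by Guedj in the introduction of \cite{Guedj2}. Dinh and Sibony \cite[Section 5.3]{DS2} constructed the Green $(p,p)$-current of an algebraically $p$-stable map under an additional dimension hypothesis. Theorem \ref{th_main} shows that this hypothesis cannot be dropped. Green currents were also constructed for generic maps in large families by De Th\'elin and Vigny \cite{DTV, Vigny}, and for a class of birational maps over number fields by Gauthier and Vigny \cite{GV}.

The following form of the equidistribution problem is not affected by our examples, and we do not settle it.

\begin{problem}
Let $f$ be an arbitrary algebraically $p$-stable map of $\P^k$ with $d_{p-1}<d_p$. Does $d_p^{-n}(f^n)^*([V]-\omega^p)$ tend to $0$ for all linear subspaces $V$ of codimension $p$ outside a countable union of proper algebraic subsets of the Grassmannian?
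\end{problem}

\section{Pull-backs of currents}\label{section_currents}

We collect here the general facts that will be used, and refer to \cite{Demailly, DS4} for pluripotential theory. The operator $\ddc$ is normalized so that $\ddc\log|\zeta|$ is the Dirac mass at $0$.

Let $f$ be a dominant meromorphic self-map of $\P^k$. Let $\pi_1,\pi_2$ be the two projections defined on a desingularization of its graph, so that $f^*=(\pi_1)_*\pi_2^*$. The sequence $p\mapsto\deg_p(f)$ is log-concave, by the Khovanskii--Teissier inequalities \cite[Section 1.6]{Lazarsfeld}. We also have $\deg_p(f\circ f')\le\deg_p(f)\deg_p(f')$, see \cite{RS}.

Fix a dense Zariski open set on which $f$ is a local biholomorphism. If $V$ is a generic linear subspace of codimension $p$, then $f^*[V]$ is the current of integration on the closure of the preimage of $V$ in that open set. We denote this variety by $f^{-1}(V)$. Its degree is $\deg_p(f)$. For an arbitrary $V$, the symbol $f^*[V]$ stands for any limit of currents $f^*[V_i]$, where the $V_i$ are generic and tend to $V$. This is the usual pull-back when $\pi_2^{-1}(V)$ has the expected dimension. Theorem \ref{th_lines}(a) holds for all choices of these limits.

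\begin{theorem}[Russakovskii--Shiffman \cite{RS}]\label{th_RS}
Assume that $f$ is algebraically $p$-stable and that $d_{p-1}<d_p$. Then $d_p^{-n}(f^n)^*([V]-\omega^p)\to0$ for all linear subspaces $V$ of codimension $p$ outside a pluripolar subset of the Grassmannian.
\end{theorem}

Let $\Omega=\omega+\ddc\psi$ be a positive current with $\psi$ continuous. We define $f^*(\Omega^p):=(\pi_1)_*\big((\pi_2^*\Omega)^p\big)$. This current has mass $\deg_p(f)$ and gives no mass to proper analytic subsets.

\begin{lemma}\label{lemma_change}
Under the hypotheses of Theorem \ref{th_RS}, $d_p^{-n}\langle(f^n)^*(\Omega^p-\omega^p),\Phi\rangle$ tends to $0$ for every continuous test form $\Phi$.
\end{lemma}
\begin{proof}
The masses being bounded, we can take $\Phi$ smooth. We have
$$\Omega^p-\omega^p=\ddc\Big(\psi\sum_{j=0}^{p-1}\Omega^j\wedge\omega^{p-1-j}\Big).$$
An integration by parts on the desingularized graph of $f^n$ bounds the pairing by $\const\,\|\psi\|_\infty\|\ddc\Phi\|_\infty\deg_{p-1}(f^n)$, which is $o(d_p^n)$.
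\end{proof}

We will also need the following classical computation.

\begin{lemma}\label{lemma_MA}
Let $h$ be a continuous subharmonic function on an open set $\Delta\subset\C$ and let $p\ge2$. On $\Delta\times\C^{p-1}$, put
$$\phi(\zeta,w):=\max\big(h(\zeta),\log|w_1|,\ldots,\log|w_{p-1}|\big).$$
Then $(\ddc\phi)^p$ is supported in $\{\log|w_1|=\cdots=\log|w_{p-1}|=h(\zeta)\}$, and its projection to $\Delta$ is $\ddc h$.
\end{lemma}
\begin{proof}
Near a point where one of the $p$ functions is smaller than $\phi$, the function $\phi$ is independent of one variable, so $(\ddc\phi)^p=0$ there. This gives the first assertion.

Let $\chi$ be a smooth function with compact support in $\Delta$. After shrinking $\Delta$, choose a constant $M$ with $h>-M$. Put $\phi_0:=\max(-M,\log|w_1|,\ldots,\log|w_{p-1}|)$. Then $(\ddc\phi_0)^p=0$, and $\phi-\phi_0$ vanishes outside the open set $U:=\{\max_i\log|w_i|<h\}$. Therefore
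$$\int\chi\,(\ddc\phi)^p=\sum_{j=0}^{p-1}\int_U(\phi-\phi_0)\,\ddc\chi\wedge(\ddc\phi)^j\wedge(\ddc\phi_0)^{p-1-j}.$$
On $U$, both $\chi$ and $\phi$ depend on $\zeta$ alone, so only the term $j=0$ remains. The current $(\ddc\phi_0)^{p-1}$ is the average of the currents $[\Delta\times\{w\}]$ over the torus $\{|w_i|=e^{-M}\}$. Hence this term is $\int(h+M)\,\ddc\chi=\int\chi\,\ddc h$.
\end{proof}

\section{Resonances}\label{section_resonance}

This section is devoted to the birational map
$$g(x,y):=\big(ux+r(x)y,\ r(x)y\big)$$
of $\P^2$. We use homogeneous coordinates $z=(z_0,z_1,z_2)$ with $x=z_1/z_0$ and $y=z_2/z_0$, and denote by $\omega_0$ the Fubini--Study form of $\P^2$. Put $A:=2(z_1-sz_0)(z_1-tz_0)$ and $B:=(z_1-z_0)^2$. Then $g$ is induced by the cubic map
$$G(z):=(z_0B,\ uz_1B+z_2A,\ z_2A).$$

Let $L_0:=\{z_2=0\}$ and $L_\infty:=\{z_0=0\}$. Consider on $L_\infty$ the pairwise distinct points
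$$e_j:=[0:1-(u/2)^j:1-u/2],\qquad j\in\Z.$$
In particular, $e_0=[0:0:1]$ and $e_1=[0:1:1]$. The following properties are read off from the formulas.
\begin{enumerate}
\item[(1)] The indeterminacy set of $g$ is $I=\{(1,0),e_0\}$.
\item[(2)] On $L_0\setminus I$, the map $g$ is the rotation $x\mapsto ux$.
\item[(3)] On $L_\infty\setminus I$, it is $\xi\mapsto u\xi/2+1$, where $\xi:=z_1/z_2$. So $g(e_j)=e_{j+1}$ for $j\ne0$.
\item[(4)] The curves contracted by $g$ are the lines $\{x=s\}$, $\{x=t\}$ and $\{x=1\}$. Their images are $(us,0)$, $(ut,0)$ and $e_1$.
\end{enumerate}

We call a number $\sigma$ {\it resonant} if $u^N\sigma=1$ for some $N\ge1$. A parameter $\theta=(s,t)$, with $s,t\not\in\{0,1\}$, is {\it non-resonant} if neither $s$ nor $t$ is resonant.

\begin{lemma}\label{lemma_degree_g}
If $\theta$ is non-resonant, then $G^n$ has finitely many zeros in $\P^2$, and so $\deg g^n=3^n$. Otherwise, $3^{-n}\deg g^n\to0$.
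\end{lemma}
\begin{proof}
If $G^n$ vanishes on a curve, some iterate of $g$ sends this curve to a point of $I$. Then the orbit of one of the three points in (4) meets $I$. By (2) and (3), this is only possible if $s$ or $t$ is resonant.

Conversely, assume that $u^N\sigma=1$, with $\sigma=s$ or $\sigma=t$. Then $G^{N+1}$ vanishes on $\{x=\sigma\}$, so $\deg g^{N+1}<3^{N+1}$. We conclude by submultiplicativity.
\end{proof}

For a non-resonant parameter, consider the probability measure
$$\mu_n=\mu_{n,\theta}:=3^{-n}(g^n)^*(\omega_0)\wedge\omega_0.$$
It is absolutely continuous. By Crofton's formula, it is the average, over all pairs of lines $(L,L')$, of the uniform measures on the $3^n$ points of $L\cap g^{-n}(L')$. We write $a_j=(x_j,y_j):=g^j(a_0)$ for the orbit of a point $a_0$.

\begin{definition}\rm
An {\it orbit sum of length $n$} is a function of the form
$$W(a_0):=\eta(a_0,a_n)+\sum_{j=0}^{n-1}\lambda_j\log|c(x_j)|.$$
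Here, $\eta$ is a continuous function on $\C^2\times\C^2$ and $\lambda_0>\cdots>\lambda_{n-1}>0$ are constants. These data do not depend on $\theta$. For each $\theta$, the function $W$ is defined outside a curve.
\end{definition}

The next proposition is the key to our results.

\begin{proposition}\label{prop_resonance}
Let $\theta=(s,t)$ be a parameter such that exactly one of $s,t$ is resonant, and let $g$ be the associated map. Put $\epsilon:=1$ if $t$ is resonant, and $\epsilon:=-1$ if $s$ is resonant. Let $W$ be an orbit sum of length $n$ and let $R\in\R$. If the parameters $\theta_i$ are non-resonant and tend to $\theta$, then
$$\limsup_{i\to\infty}\ \mu_{n,\theta_i}\{\epsilon W\le R\}\le3^{-n}\deg g^n.$$
\end{proposition}
\begin{proof}
Let $g_i$ be the map with parameter $\theta_i$, and let $\sigma$ be the one of $s,t$ which is not resonant. Almost every pair of lines $(L,L')$ has the following properties.
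\begin{enumerate}
\item[(i)] The forward $g$-orbits of the four points $L\cap L_\infty$, $L\cap L_0$, $e_1$ and $(u\sigma,0)$ avoid $I$ and $L'$.
\item[(ii)] The map $g^n:L\to\P^2$ is transverse to $L'$.
\item[(iii)] For every $i$, the set $L\cap g_i^{-n}(L')$ has $3^n$ points. Up to time $n$, their $g_i$-orbits avoid $L_0$, $L_\infty$ and the lines contracted by $g_i$.
\end{enumerate}
Fix such a pair. Call a point of $L\cap g_i^{-n}(L')$ {\it bad} if $\epsilon W\le R$ at this point. By Crofton's formula and Fatou's lemma, it is enough to show that there are at most $\deg g^n$ bad points when $i$ is large.

Suppose not. After extracting a subsequence, we can choose $\deg g^n+1$ distinct bad points for each $i$, in such a way that each of the corresponding orbits converges in $(\P^2)^{n+1}$. Let $(a_0,\ldots,a_n)$ be one of the limits. Then $a_0\in L$, $a_n\in L'$, and $a_{j+1}=g(a_j)$ whenever $a_j\not\in I$. By (i), no $a_j$ belongs to one of the four orbits listed there.

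We claim that all the $a_j$ lie in $\C^2$. This holds for $a_0$, which is not the point $L\cap L_\infty$. Every orbit of $g_i$ satisfies $x_{j+1}-y_{j+1}=ux_j$. So if $a_j\in\C^2$ and $a_{j+1}\in L_\infty$, then $a_{j+1}=e_1$, which is excluded. The claim follows by induction. Write $a_j=(x_j^*,y_j^*)$. Since $a_0$ is not the point $L\cap L_0$ and no $a_{j+1}$ equals $(u\sigma,0)$, we have
\begin{equation}\label{eq_avoid}
y_0^*\ne0\qquad\mbox{and}\qquad x_j^*\ne\sigma\quad\mbox{for }0\le j<n.
\end{equation}

If $x_j^*\ne1$ for all $j<n$, then the maps $g_i^n$ are holomorphic near $a_0$ and converge there to $g^n$. By (ii) and Hurwitz's theorem, only one of our sequences of bad points can converge to $a_0$. Moreover, there are at most $\deg g^n$ points $a_0$ of this kind. So we can choose a limit such that $x_l^*=1$ for some $l<n$. We show that $\epsilon W\to+\infty$ along the corresponding sequence of orbits, which is a contradiction. In the rest of the proof, $x_j,y_j,s,t$ refer to this sequence and depend on $i$. The term $\eta$ stays bounded.

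Assume first that $\epsilon=1$. By (\ref{eq_avoid}), each $x_j-s$ has a finite non-zero limit. So every $\log|c(x_j)|$ is bounded from below. Since $x_l\to1$, we have $\log|c(x_l)|\to+\infty$. Hence $W\to+\infty$.

Assume now that $\epsilon=-1$. The orbit may then approach both the zero and the pole of $c$. We use the identity
$$c(x_j)=\frac{y_{j+1}}{2(x_j-t)\,y_j}\cdot$$
By (\ref{eq_avoid}), each $x_j-t$ has a finite non-zero limit. With $\lambda_n:=0$, a summation by parts gives
$$W=-\lambda_0\log|y_0|+\sum_{j=1}^n(\lambda_{j-1}-\lambda_j)\log|y_j|+O(1).$$
The first term is bounded by (\ref{eq_avoid}). The coefficients $\lambda_{j-1}-\lambda_j$ are positive, so the other terms are bounded from above. Finally, passing to the limit in
$$(x_l-1)^2\,y_{l+1}=2(x_l-s)(x_l-t)\,y_l$$
gives $y_l^*=0$. So $l\ge1$ and $\log|y_l|\to-\infty$. Hence $W\to-\infty$.
\end{proof}

\begin{corollary}\label{cor_baire}
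For each $n\geq 1$, let $W_n$ be an orbit sum of length $n$. There is a dense $G_\delta$ subset of $\T$, made of non-resonant parameters, on which the following holds. For every integer $m\ge1$ and each sign $\epsilon=\pm1$, there is an $N\ge m$ such that
\begin{equation}\label{eq_baire}
\mu_n\{\epsilon W_n\le m\}<1/m\qquad\mbox{for all } N\le n\le mN.
\end{equation}
\end{corollary}
\begin{proof}
The resonant numbers form a countable dense subset of the unit circle. So the non-resonant parameters form a dense $G_\delta$ subset $\T^*$ of $\T$.

Fix $m$ and $\epsilon$. The parameters $\theta\in\T$ to which Proposition \ref{prop_resonance} applies with the sign $\epsilon$ are dense. For such a $\theta$, Lemma \ref{lemma_degree_g} gives an $N\ge m$ with $3^{-n}\deg g^n<1/m$ for $n\ge N$. Apply the proposition to the finitely many $n$ between $N$ and $mN$. We find that (\ref{eq_baire}) holds for all parameters of $\T^*$ in an open neighbourhood of $\theta$. The union $U_{m,\epsilon}$ of these neighbourhoods is open and dense in $\T$. The intersection of $\T^*$ with all the $U_{m,\epsilon}$ is the required set.
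\end{proof}

\section{Divergence of the pull-backs}\label{section_divergence}

We now return to the map (\ref{eq_f}) and prove Theorem \ref{th_main}. Throughout this section, the parameter is non-resonant. Put $q:=k-2$ and use homogeneous coordinates $[z:w]$ on $\P^k$, with $z\in\C^3$ and $w\in\C^q$. If $C:=z_1-sz_0$, then $f$ is induced by
$$F(z,w):=\big(G(z),\ C(z)w_1^2,\ldots,C(z)w_q^2\big).$$
The iterates are
$$F^n(z,w)=\big(G^n(z),\ K_n(z)w_1^{2^n},\ldots,K_n(z)w_q^{2^n}\big),\qquad K_n:=\prod_{j=0}^{n-1}(C\circ G^j)^{2^{n-1-j}}.$$
Let $O:=\{z=0\}$ and let $\pi:\P^k\setminus O\to\P^2$ be the projection $[z:w]\mapsto[z]$.

\begin{lemma}\label{lemma_degree_f}
We have $\deg_p(f^n)=(3\cdot2^{p-1})^n$ for $1\le p\le k-1$, and $\deg_k(f^n)=2^{qn}$.
\end{lemma}
\begin{proof}
The case $p=1$ follows from Lemma \ref{lemma_degree_g}. The case $p=k$ holds because $g$ is birational.

The hyperplane $\{C=0\}$ is contracted by $f$ to a point. A generic subspace $V$ of codimension $2$ is the intersection of two hyperplanes, one of which contains this point. The equation of that hyperplane pulls back to the product of $C$ and a quadratic form. So the components of $f^{-1}(V)$ are components of the intersection of a quadric and a cubic, and $\deg_2(f)\le6$. Log-concavity gives $\deg_p(f)\le3\cdot2^{p-1}$, and submultiplicativity gives the upper bound for $f^n$.

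The preimage under $f^n$ of a generic line projects with degree $2^{qn}$ onto a plane curve of degree $3^n$. Hence $\deg_{k-1}(f^n)\ge3^n2^{qn}$. Log-concavity between $p=1$ and $p=k-1$ gives the lower bound for the other values of $p$.
\end{proof}

Let $\|z\|$ be the Euclidean norm and put $|w|:=\max_i|w_i|$. Define
$$\tau:=\log\frac{|w|}{\|z\|}\qquad\mbox{and}\qquad v_n:=2^{-n}\log\frac{\|G^n(z)\|}{|K_n(z)|}-\log\|z\|.$$
As $K_n$ has degree $3^n-2^n$, the function $v_n$ is defined on $\P^2$. In affine coordinates,
\begin{equation}\label{eq_vn}
-v_n=\log\|(1,x_0,y_0)\|-2^{-n}\log\|(1,x_n,y_n)\|+\sum_{j=0}^{n-1}2^{-j-1}\log|c(x_j)|.
\end{equation}
So $-v_n$ is an orbit sum of length $n$.

Fix $2\le p\le k-1$. We construct a test form which detects the distribution of $v_n$ with respect to $\mu_n$. To a line $L\subset\P^2$ and linear forms $\ell_p,\ldots,\ell_q$ on $\C^3$, associate the $p$-dimensional manifold
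$$\Pi:=\{[z:w]\in\P^k\setminus O,\quad [z]\in L,\quad w_i=\ell_i(z)\mbox{ for }p\le i\le q\}.$$
There are no forms $\ell_i$ when $p=k-1$. Let $\Theta$ be the average of the currents $[\Pi]$, where $L$ follows the unitarily invariant law, each $\ell_i$ follows a smooth law supported in the unit ball, and all are independent. Then $\Theta$ is a smooth positive $(k-p,k-p)$-form on $\P^k\setminus O$. For $p=k-1$, it is $\pi^*(\omega_0)$.

\begin{proposition}\label{prop_test}
Let $\chi:\R\to[0,1]$ be a continuous function, equal to $1$ on $(-\infty,0]$ and to $0$ near $+\infty$. Then $\chi(\tau)\Theta$ is a continuous form on $\P^k$, and
$$\big\langle d_p^{-n}(f^n)^*(\omega^p),\chi(\tau)\Theta\big\rangle=\int\chi(v_n)\,d\mu_n+o(1).$$
If $p=k-1$, it is enough that $\chi=1$ near $-\infty$ and $\chi=0$ near $+\infty$.
\end{proposition}
\begin{proof}
The form is continuous because $\chi(\tau)$ vanishes near $O$. Let $\Omega$ be the current on $\P^k$ with potential $\log\max(\|z\|,|w|)$. By Lemma \ref{lemma_change}, it is enough to prove the identity
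\begin{equation}\label{eq_exact}
\big\langle(f^n)^*(\Omega^p),\chi(\tau)\Theta\big\rangle=d_p^n\int\chi(v_n)\,d\mu_n.
\end{equation}
We can compute on the set $\{K_n\ne0,\ G^n\ne0\}$, whose complement carries no mass. There, $(f^n)^*(\Omega)$ has the continuous potential $2^n\max(v_n+\log\|z\|,\log|w|)$. The left-hand side of (\ref{eq_exact}) is the average of the integrals of $\chi(\tau)\big((f^n)^*\Omega\big)^p$ over the slices $\Pi$. This is clear for smooth potentials, and follows for continuous ones by locally uniform approximation.

Fix a slice such that $L$ avoids the zeros of $G^n$ and is not contained in $\{K_n=0\}$. On $L^\circ:=L\setminus\{K_n=0\}$, put
$$\widetilde v:=\max\Big(v_n,\ \log\frac{|\ell_p|}{\|z\|},\ldots,\log\frac{|\ell_q|}{\|z\|}\Big).$$
Using local holomorphic lifts of $L$ to $\C^3$, we apply Lemma \ref{lemma_MA} to $h:=\widetilde v+\log\|z\|$. The measure on $\Pi$ is supported in $\{\tau=\widetilde v\}$, and the integral over $\Pi$ is
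\begin{equation}\label{eq_slice}
2^{pn}\int_{L^\circ}\chi(\widetilde v)\,(\omega_0+\ddc\widetilde v).
\end{equation}

We can replace $\widetilde v$ by $v_n$ in (\ref{eq_slice}). For $p=k-1$ the two functions are equal. In general, they agree on the open set $\{v_n>0\}$, and outside this set $\chi(\widetilde v)=\chi(v_n)=1$. So the two integrals with $1-\chi$ in place of $\chi$ are equal. Moreover, $v_n\to+\infty$ at the zeros of $K_n$. Hence $\widetilde v-v_n$ has compact support in $L^\circ$, and the two measures have the same total mass.

Since $\omega_0+\ddc v_n=2^{-n}(g^n)^*(\omega_0)$ on $L^\circ$, the quantity (\ref{eq_slice}) equals
$$2^{(p-1)n}\int_L\chi(v_n)\,(g^n)^*(\omega_0).$$
Averaging over $L$ gives (\ref{eq_exact}).
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th_main}.}
Let $\Rc$ be given by Corollary \ref{cor_baire} for $W_n:=-v_n$, and take a parameter in $\Rc$. Assertion (a) is Lemma \ref{lemma_degree_f}.

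Fix $\chi$ as in Proposition \ref{prop_test} and put $b_n:=\int\chi(v_n)\,d\mu_n\in[0,1]$. Let $m$ be large. With $\epsilon=1$, the corollary gives an interval $[N,mN]$, $N\geq m$, on which $b_n>1-1/m$. With $\epsilon=-1$, it gives such an interval on which $b_n<1/m$. So both $0$ and $1$ are limit values of $(b_n)$ and of its Ces\`aro means. Proposition \ref{prop_test} now gives (b), and (c) follows from Theorem \ref{th_RS}.
\hfill$\square$

\begin{remark}\label{rk_limits}\rm
The intervals in this proof are arbitrarily long. So replacing $f$ by an iterate does not restore the convergence.

When $k=3$, the set $O$ is a point $o$. The Lelong number at $o$ of a positive closed $(2,2)$-current $S$ of mass $1$ is
\begin{equation}\label{eq_lelong}
\nu(S,o)=1-\int_{\P^3\setminus\{o\}}S\wedge\pi^*(\omega_0).
\end{equation}
Let $S$ be a limit value of $6^{-n}(f^n)^*(\omega^2)$ along the above intervals, with $m\to\infty$. We apply Proposition \ref{prop_test} with all possible $\chi$. If $\epsilon=-1$, the integral in (\ref{eq_lelong}) vanishes, so $\nu(S,o)=1$. If $\epsilon=1$, the measure $S\wedge\pi^*(\omega_0)$ gives mass $1$ to the plane $\{w=0\}$, so $S$ is supported in this plane.
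\end{remark}

\section{Exceptional lines}\label{section_lines}

In this section, $k=3$ and $|s|,|t|\not\in\{0,1\}$. The parameter is non-resonant, so $f$ is totally algebraically stable by Lemma \ref{lemma_degree_f}. We first construct the Green current.

Write $T_n^\pm:=3^{-n}(g^{\pm n})^*(\omega_0)=\omega_0+\ddc\gamma_n^\pm$. The potentials can be normalized so that $\gamma_n^\pm\le0$ decrease to quasi-plurisubharmonic functions $\gamma^\pm$, see \cite{Sibony}. Put $T^\pm:=\omega_0+\ddc\gamma^\pm$.

Let $\Ic^\pm$ be the closure of the union of the indeterminacy sets of the $g^{\pm n}$, $n\geq 1$. The set $\Ic^+$ consists of the circle $|x|=1$ in $L_0$ and of the closure of $\{e_j,\ j\le0\}$. The set $\Ic^-$ consists of the circles $|x|=|s|$ and $|x|=|t|$ in $L_0$ and of the closure of $\{e_j,\ j\ge1\}$. So $\Ic^+\cap\Ic^-=\varnothing$. For an algebraically stable birational map of $\P^2$ with this property, a theorem of Diller says that $\gamma^\pm$ is finite and continuous outside $\Ic^\pm$, see \cite[Theorem 3.1]{DG} and the paragraph following its proof.

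\begin{lemma}\label{lemma_approx}
For every $\delta>0$, there is a continuous function $h$ on $\P^2$ such that $\int|v_n-h|\,d\mu_n<\delta$ for all large $n$.
\end{lemma}
\begin{proof}
Let $P$ be a non-zero homogeneous polynomial, normalized so that $\psi:=\log(|P|/\|z\|^{\deg P})$ is at most $-1$. We have
$$\int\psi\,T_n^\pm\wedge\omega_0=\int\psi\,\omega_0^2+\int_{[P=0]}\gamma_n^\pm\,\omega_0-\deg P\int\gamma_n^\pm\,\omega_0^2,$$
and the same identity holds for $T^\pm$ and $\gamma^\pm$. Since $\Ic^\pm$ contains no complex curve, $\gamma^\pm$ is integrable on $\{P=0\}$. By monotone convergence,
\begin{equation}\label{eq_psi}
\int\psi\,T_n^\pm\wedge\omega_0\longrightarrow\int\psi\,T^\pm\wedge\omega_0>-\infty.
\end{equation}

For $0\le j\le n$, a change of variables gives
$$\int|\psi\circ g^j|\,d\mu_n=\int|\psi|\,T^+_{n-j}\wedge T_j^-,$$
where the last integral is taken over the set where both forms are smooth. Near each point of $\P^2$, one of the two sequences $(\gamma_n^+)$, $(\gamma_n^-)$ is uniformly bounded. So the Chern--Levine--Nirenberg inequality and (\ref{eq_psi}) bound this integral independently of $j$ and $n$.

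For fixed $m$, take for $P$ a multiple of the product of $K_m$ and a component of $G^m$. Then $v_m$ is continuous outside $\{P=0\}$ and $|v_m|\le\const\,|\psi|$. By (\ref{eq_vn}), we have $v_n=\sum_{j<n}2^{-j}\,v_1\circ g^j$. The previous bound, applied to $v_1$, gives
$$\int|v_n-v_m|\,d\mu_n\le\const\cdot2^{-m}\qquad\mbox{for }n\ge m.$$
Fix $m$ so that this is less than $\delta/2$, and take the corresponding $\psi$.

We have $\mu_n=T_n^+\wedge\omega_0\to T^+\wedge\omega_0$. For $M>0$, the function $\max(\psi,-M)$ is continuous, so (\ref{eq_psi}) gives
$$\limsup_{n\to\infty}\int_{\{\psi<-2M\}}|\psi|\,d\mu_n\le2\int\big(\max(\psi,-M)-\psi\big)\,T^+\wedge\omega_0.$$
The right-hand side tends to $0$ as $M\to\infty$. Take $M$ large. We obtain $h$ by multiplying $v_m$ by a cut-off function which equals $1$ on $\{\psi\ge-2M\}$ and vanishes near $\{P=0\}$.
\end{proof}

A line of $\P^3$ which does not contain $o$ has the form $V=\{[z]\in L',\ w=\ell(z)\}$, where $L'$ is a line of $\P^2$ and $\ell$ is a linear form. For generic $V$, the curve $f^{-n}(V)$ lies over $\Gamma:=g^{-n}(L')$ and is given by the equation
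\begin{equation}\label{eq_preimage}
w^{2^n}=\ell(G^n(z))/K_n(z).
\end{equation}

\begin{proposition}\label{prop_green}
The currents $S_n:=6^{-n}(f^n)^*(\omega^2)$ converge to a current $T_2$, and $\nu(T_2,o)=0$.
\end{proposition}
\begin{proof}
For generic $V$, the curve $f^{-n}(V)$ has degree $6^n$ and projects with degree $2^n$ onto the curve $\Gamma$ of degree $3^n$. So it does not contain $o$. This means that the right-hand side of (\ref{eq_preimage}) has no pole on the normalization of $\Gamma$. Let $\Phi$ be a smooth $(1,1)$-form with compact support in $\P^3\setminus\{o\}$. The Poincar\'e--Lelong formula gives
$$\langle(f^n)^*[V],\Phi\rangle=\int_{\pi^{-1}(\Gamma)}\Big(\log\frac{|w^{2^n}-\ell(G^n)/K_n|}{\|z\|^{2^n}}\ \ddc\Phi+2^n\pi^*(\omega_0)\wedge\Phi\Big).$$

We average this identity, with $\ell$ a standard Gaussian form and $L'$ following the invariant law. The average in $\ell$ of the logarithm is $2^n\max(\tau,v_n)+O(1)$, with an absolute constant. The law of $V$ is absolutely continuous. So Theorem \ref{th_RS} and dominated convergence give
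$$\langle S_n,\Phi\rangle=\int\pi^*(T_n^+)\wedge\big(\max(\tau,v_n)\,\ddc\Phi+\pi^*(\omega_0)\wedge\Phi\big)+o(1).$$
Replacing $v_n$ by the function $h$ of Lemma \ref{lemma_approx} changes the integral by $O(\delta)$, with a constant depending only on $\Phi$. The new integral converges, because $\max(\tau,h)$ is continuous on $\P^3\setminus\{o\}$. As $\delta$ is arbitrary, $\langle S_n,\Phi\rangle$ converges. A positive closed current of bidimension $(1,1)$ has no mass at a point. Hence $(S_n)$ has only one limit value $T_2$.

By Lemma \ref{lemma_approx}, the integrals $\int|v_n|\,d\mu_n$ are bounded. So Proposition \ref{prop_test} shows that $\langle T_2,\chi(\tau-R)\pi^*(\omega_0)\rangle\to1$ as $R\to+\infty$. By (\ref{eq_lelong}), $\nu(T_2,o)=0$.
\end{proof}

Let $\Hc$ be the set of lines which meet the plane $\{y=0\}$ in a single point, of the form $(x,0,w)\in\C^3$ with $|x|=|s|$ and $w\ne0$. These lines do not contain $o$. They form a locally closed real hypersurface of the Grassmannian. For $N\ge1$, let $\Hc_N\subset\Hc$ be the complex hypersurface defined by $x=u^Ns$. The union of the $\Hc_N$ is dense in $\Hc$. In particular, it is Zariski dense in the Grassmannian.

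\begin{lemma}\label{lemma_exceptional}
If $V\in\Hc_N$ and $n\ge N$, then $\nu\big(6^{-n}(f^n)^*[V],o\big)\ge3^{-N}$.
\end{lemma}
\begin{proof}
Write $V=\{[z]\in L',\ w=\ell(z)\}$ and put $a:=(u^Ns,0)\in L'$. The form $\ell$ does not vanish at $a$. Let $V_i\to V$ be generic lines such that $(f^n)^*[V_i]\to(f^n)^*[V]$. They are given by data $L_i'\to L'$ and $\ell_i\to\ell$.

The map $g^N$ contracts $\{C=0\}$ to $a$. So the polynomial $Q:=C\circ G^{n-N}$, of degree $3^{n-N}$, divides the pull-back by $G^n$ of the equation of $L'$. It also divides $K_n$. Let $L$ be a generic line of $\P^2$. At least $3^{n-N}$ points of $L\cap g^{-n}(L_i')$ converge to zeros of $Q$. At such a zero, $K_n=0$ and $\ell(G^n)\ne0$. By (\ref{eq_preimage}), at least $2^n3^{n-N}$ intersection points of $f^{-n}(V_i)$ with the plane over $L$ converge to $o$. This is a generic plane through $o$. So the limit cycle has multiplicity at least $2^n3^{n-N}$ at $o$.
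\end{proof}

\noindent
{\bf Proof of Theorem \ref{th_lines}.}
The current $T_2$ is given by Proposition \ref{prop_green}. By upper semi-continuity, the positive closed $(2,2)$-currents of mass $1$ with Lelong number at least $3^{-N}$ at $o$ form a compact set. Its distance $\delta_N$ to $T_2$ is positive. So (a) follows from Lemma \ref{lemma_exceptional}.

For (b), enlarge $\Zc$ so that the lines outside $\Zc$ are generic for every $f^n$. Let $m\geq 1$ and $V\in\Hc_N$. Choose $n\ge\max(m,N)$ with $\epsilon_n<\delta_N$. By Lemma \ref{lemma_exceptional} and compactness, every line $V'\not\in\Zc$ close enough to $V$ satisfies
$$\dist\big(6^{-n}(f^n)^*[V'],T_2\big)>\epsilon_n.$$
So there is a dense open subset of $\Hc$ in which every line outside $\Zc$ satisfies this inequality for some $n\ge m$. Since $\Hc$ is a real hypersurface, $\Zc\cap\Hc$ is meagre in $\Hc$. Baire's theorem gives the result.
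\hfill$\square$

\medskip\noindent
{\bf Proof of Corollary \ref{cor_galois}.}
The zero set of a non-zero polynomial in $(s,t)$ is nowhere dense in $\T$. So $\Rc$ contains a pair $(s,t)$ which is algebraically independent over $\Q(i)$. There is an automorphism of $\C$ which fixes $i$ and sends $(s,t)$ to $(2s,2t)$. It transforms $f_{s,t}$ into $f_{2s,2t}$. We apply Theorem \ref{th_main} to the first map and Theorem \ref{th_lines} to the second.
\hfill$\square$

\section{Polynomial and birational maps}\label{section_other}

It remains to prove Theorem \ref{th_other}. The polynomial examples are the homogeneous lifts of the maps considered above.

\medskip\noindent
{\bf Proof of Theorem \ref{th_other}(a).}
Let $f$ be a map of $\P^{k-1}$ given by Theorem \ref{th_main}. Let $F$ be its cubic lift to $\C^k$, regarded as a meromorphic map of $\P^k$. Denote by $\varpi:\P^k\setminus\{0\}\to\P^{k-1}$ the projection from the origin.

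Let $V\subset\P^k$ be a generic linear subspace of codimension $p\geq 1$. Then $\varpi(V)$ is a generic linear subspace of codimension $p-1$. A small ball around $0$ is disjoint from $V$ and is mapped into itself by $F$. So it is disjoint from all the $F^{-n}(V)$. On positive closed currents supported outside this ball, $\varpi_*$ is continuous and preserves the mass. Since $F^n$ has degree $3^n$ on the generic lines through $0$, we have
$$\varpi_*(F^n)^*[V]=3^n(f^n)^*[\varpi(V)].$$
It follows that $\deg_p(F^n)=3^n\deg_{p-1}(f^n)$. So $F$ is totally algebraically stable and $d_0(F)<\cdots<d_{k-1}(F)$.

Suppose that $F$ has a Green $(p,p)$-current, with $3\le p\le k-1$. By Theorem \ref{th_RS}, the normalized pull-backs of almost every $V$ converge. Then so do those of $\varpi(V)$, which contradicts Theorem \ref{th_main}(c).
\hfill$\square$

\medskip

For the birational example, we replace the squaring map of the fibers by a monomial automorphism. Let $M$ be the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\rho:=(3+\sqrt5)/2$ its spectral radius. Denote by $(\alpha_n,\beta_n)$ the first column of $M^n$. For $n\geq 0$, the sequence $(\alpha_n)$ is strictly increasing and comparable to $\rho^n$, and $0\le\beta_n\le\alpha_n$. For a non-resonant parameter, define on $X=\P^2\times\P^1\times\P^1$ the birational map
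$$\varphi(x,y,w_1,w_2):=\big(g(x,y),\ c(x)w_1^2w_2,\ w_1w_2\big).$$
By the product formula \cite{DN}, its dynamical degrees are $1,3,3\rho,3,1$. Put $c_j:=c\circ g^j$. With the usual notation for monomials, the last two coordinates of $\varphi^n$ are
\begin{equation}\label{eq_monomial}
w^{(n)}=w^{M^n}\prod_{j=0}^{n-1}\big(c_j^{\alpha_{n-1-j}},\ c_j^{\beta_{n-1-j}}\big).
\end{equation}
Let $\omega_0,\omega_1,\omega_2$ be the Fubini--Study forms of the three factors of $X$.

\begin{lemma}\label{lemma_mass}
If $\Phi$ and $\Phi'$ are products of two of the forms $\omega_i$, then
$$\int(\varphi^n)^*(\Phi)\wedge\Phi'=O\big((3\rho)^n\big).$$
\end{lemma}
\begin{proof}
The integral is the number of points which satisfy generic linear conditions of type $\Phi'$ and whose image under $\varphi^n$ satisfies generic linear conditions of type $\Phi$. If one of the two forms is $\omega_0^2$, this number is $0$ or $1$. If $\Phi=\omega_0\wedge\omega_i$ and $\Phi'=\omega_0\wedge\omega_j$ with $i,j\ge1$, it is $3^n$ times an entry of $M^n$.

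Let $\Phi=\omega_0\wedge\omega_i$, $i\geq 1$, and $\Phi'=\omega_1\wedge\omega_2$. The integral is the degree of the function $w_i^{(n)}$ on the curve $g^{-n}(L')$, for a fixed $w$ and a generic line $L'$. On this curve, parametrized by $L'$, the function $c_j$ has degree at most $2\cdot3^{n-j}$. Its exponent in (\ref{eq_monomial}) is $O(\rho^{n-j})$. Summing over $j$ gives the estimate. If $\Phi$ and $\Phi'$ are exchanged, we solve (\ref{eq_monomial}) for $w$ and work on a generic line $L$. Then $c_j$ has degree at most $2\cdot3^j$ and exponent $O(\rho^j)$.

Finally, let $\Phi=\Phi'=\omega_1\wedge\omega_2$ and $n\geq 2$. Let $Z$ be the direct image of the cycle $\P^2$ in $(\P^1)^n$ under $(c_0,\ldots,c_{n-1})$. Let $Y$ be the closure of a generic fiber of the monomial map $(\C^*)^n\to(\C^*)^2$ which appears in (\ref{eq_monomial}). As $(\P^1)^n$ is homogeneous, the integral is at most the intersection number
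$$Y\cdot Z=\sum_{0\le i<j<n}\beta_{j-i}\,\deg(c_i,c_j).$$
Here, $\beta_{j-i}$ is the absolute value of the determinant of the exponents of $c_i$ and $c_j$, and $\deg(c_i,c_j)$ is the topological degree of the map $(c_i,c_j)$. Since $g$ is birational, the latter equals $\deg(c_0,c_{j-i})\le4\cdot3^{j-i}$. So the sum is $O\big(\sum_{l<n}(n-l)(3\rho)^l\big)=O\big((3\rho)^n\big)$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th_other}(b).}
Choose the parameter in the set given by Corollary \ref{cor_baire} for the orbit sums
$$W_n:=\sum_{j=0}^{n-1}\frac{\alpha_{n-1-j}}{\alpha_n}\log|c_j|.$$
Let $\chi$ be as in Proposition \ref{prop_test}. Put $\Psi:=\omega_0\wedge\omega_2$ and $\Psi':=\chi(\log|w_1|)\Psi$. For fixed $z$ and $w_2$, the equation $w_1^{(n)}=\zeta$ has $\alpha_n$ solutions $w_1$, all of the same modulus. Therefore $\langle(\varphi^n)^*(\omega_0\wedge\omega_1),\Psi\rangle=3^n\alpha_n$, and
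$$\frac{\langle(\varphi^n)^*(\omega_0\wedge\omega_1),\Psi'\rangle}{3^n\alpha_n}=\int\chi\Big(\frac{\log|\zeta|-\beta_n\log|w_2|}{\alpha_n}-W_n(z)\Big)\,d\mu_n(z)\,\omega_1(\zeta)\,\omega_2(w_2).$$
The fraction inside $\chi$ is bounded by $\big|\log|\zeta|\big|+\big|\log|w_2|\big|$. So by (\ref{eq_baire}), both $0$ and $1$ are limit values of this sequence.

Take $\omega_X:=\omega_0+\omega_1+\delta\omega_2$ with $\delta>0$ small. Then
$$\omega_X^2=\omega_0^2+2\,\omega_0\wedge\omega_1+2\delta\,(\omega_0+\omega_1)\wedge\omega_2,$$
and $(\varphi^n)^*(\omega_0^2)\wedge\Psi=0$. Put $R_n:=(\varphi^n)^*(\omega_X^2)$. By Lemma \ref{lemma_mass}, the mass of $R_n$ and the number $\langle R_n,\Psi\rangle$ are both comparable to $(3\rho)^n$. By the same lemma, for $\delta$ small enough, the ratio $\langle R_n,\Psi'\rangle/\langle R_n,\Psi\rangle$ has a limit value below $1/3$ and another above $2/3$.

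If positive multiples of the $R_n$ converged to a current $R\ne0$, we would have $\langle R,\Psi\rangle>0$, and this ratio would converge. This contradiction ends the proof.
\hfill$\square$

\end{document}
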